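\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exm}{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\widehat{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{The $\widehat{A}$-genus of almost Ricci flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gromov and Gallot proved that a closed spin $4k$-manifold of almost nonnegative Ricci curvature satisfies $|\A|\le 2^{2k-1}$, whereas nonnegative Ricci curvature forces $|\A|\le 2^k$. We show that their bound is sharp in dimension eight, by constructing a simply connected almost Ricci flat spin $8$-manifold with $\A=8$. It follows that the bound $2^k$ fails for almost Ricci flat manifolds in every dimension $4k\ge 8$.
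\end{abstract}

\section{Introduction}

Let $M$ be a closed connected spin manifold of dimension $4k$. Its $\A$-genus is the index of the Dirac operator. If $M$ has nonnegative Ricci curvature, then all harmonic spinors are parallel, and the classification of holonomy groups gives
\begin{equation}\label{hol}
|\A(M)|\le 2^k .
\end{equation}
Equality holds for a product of K3 surfaces.

Write $D(g)$ for the diameter of a metric $g$. We say that $M$ has almost nonnegative Ricci curvature if it carries metrics $g_i$ with
$$\Ric(g_i)\ge -\frac1i,\qquad D(g_i)\le 1,$$
and that $M$ is almost Ricci flat if one can arrange $|\Ric(g_i)|\le \frac1i$. Gromov \cite{Gr} and Gallot \cite{Ga} showed that almost nonnegative Ricci curvature implies
\begin{equation}\label{gg}
|\A(M)|\le 2^{2k-1}.
\end{equation}
The number on the right is the rank of a half spinor bundle. The same method gives $b_1(M)\le\dim M$, which is sharp because of the torus. For the $\A$-genus, \eqref{hol} and \eqref{gg} agree only when $k=1$. One would like to know whether \eqref{gg} is attained in a higher dimension, or whether \eqref{hol} survives a small amount of negative curvature.

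Several results point towards rigidity. Kapovitch and Lott \cite{KL} proved that a noncollapsed almost Ricci flat spin $4$-manifold with $\A\ne0$ is diffeomorphic to a K3 surface. Chen, Ge and Han \cite{CGH} proved that $\A$ vanishes if the Ricci curvature is almost nonnegative and the fundamental group is infinite. See \cite{L} for vanishing theorems under sectional curvature bounds. As far as we know, no manifold of almost nonnegative Ricci curvature violating \eqref{hol} has been found before. Our main result settles the question in dimension eight.

\begin{thm}\label{main}
There is a closed simply connected spin manifold $M^8$ which is almost Ricci flat and satisfies $\A(M^8)=8$. In particular, \eqref{gg} is sharp in dimension eight.
\end{thm}

Taking products, we get the following

\begin{cor}\label{cor}
For every $k\ge2$ there is a closed simply connected almost Ricci flat spin $4k$-manifold with $\A=2^{\lfloor 3k/2\rfloor}>2^k$. It is not oriented bordant to any connected spin manifold of nonnegative scalar curvature.
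\end{cor}

Thus \eqref{hol} is unstable in every dimension $4k\geq 8$. We do not know whether \eqref{gg} is sharp for $k\ge3$. The following example explains where the number $8$ comes from and what has to be overcome.

\begin{exm}\label{kummer}
The flat orbifold $T^{4k}/\pm1$ has a spin structure with $2^{2k-1}$ positive parallel spinors and no negative ones. For $k=1$, its singular points can be replaced by Eguchi--Hanson spaces, and the result is a K3 surface. For $k=2$, Calabi's Ricci flat metric resolves $\C^4/\Z_4$. On the blow up of $\C^4/\pm1$, however, the same metric has cone angle $4\pi$ along the exceptional divisor, and so carries concentrated negative curvature.
\end{exm}

The proof of Theorem \ref{main} enlarges the isotropy groups of $T^8/\pm1$ before resolving them. We collapse a circle in $T^4$ and insert Taub--NUT spaces of both orientations. This gives an almost Ricci flat orbifold $Y$ with an involution $\iota$ whose fixed points are exactly the singular points of $Y$. In $(Y\times Y)/\iota$, the deepest singular points are modelled on
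$$\C^4/\langle \sqrt{-1}\cdot Id,\ \mathrm{diag}(1,1,-1,-1)\rangle,$$
and Calabi's metric can now be used. What remains is a singular set of codimension four, which we remove with the next theorem.

\begin{thm}\label{res}
Let $(X,g)$ be a closed connected Riemannian orbifold whose singular set is a closed manifold $S$ of codimension four, with isotropy group acting as $\pm1$ on the normal spaces. Let $I$ be a parallel orthogonal complex structure on the normal spaces, and let $M$ be obtained by blowing up the origin of each normal cone $\C^2/\pm1$. Then for every $\varepsilon>0$ there is a metric $g'$ on $M$ with
$$\max|\Ric(g')|\le\max|\Ric(g)|+\varepsilon,\qquad D(g')\le D(g)+\varepsilon .$$
\end{thm}

No complex structure on $X$ is required here. This matters, because to obtain a spin manifold we must take $I$ to induce the normal orientation opposite to the one coming from $\C^4$. Finally, the orbifold index theorem gives $\A(M^8)\equiv\pm8 \pmod{64}$, and \eqref{gg} then determines $\A(M^8)$ up to sign.

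The construction uses several earlier ideas. Anderson \cite{An} produced almost Ricci flat manifolds by inserting Ricci flat pieces into a collapsing torus. Our orbifold $Y$ is modelled on Foscolo's collapse of K3 surfaces to $T^3/\pm1$ \cite{F}, in which all the pieces have the same orientation. Gluing with opposite orientations was studied by Brendle and Kapouleas \cite{BK}. Joyce \cite{J} resolved quotients of $\R^8$ by Calabi's metric using different complex structures, and bundles of Eguchi--Hanson spaces appear in the $G_2$ construction of Joyce and Karigiannis \cite{JK}.

\section{Basic properties of the $\A$-genus}

This section records three known facts. We recall the proofs of \eqref{gg} and \eqref{hol}, since we need their exact constants.

\begin{thm}[\cite{Ga,Gr}]\label{GG}
If $M^{4k}$ is a closed connected spin manifold of almost nonnegative Ricci curvature, then $|\A(M)|\le2^{2k-1}$.
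\end{thm}

\begin{proof}
Let $s$ be a harmonic spinor for $g_i$. The Lichnerowicz formula and Kato's inequality give $|s|\Delta|s|\ge-\frac{k}{i}|s|^2$, where $\Delta=\mathrm{tr}\Hess$. By the mean value inequality of \cite[pages 395--397]{B},
$$\max|s|^2\le \frac{B_i}{\mathrm{vol}(g_i)}\int_M|s|^2,$$
where $B_i$ depends only on $k$ and $i$, and $B_i\to1$. Let $s_1,\dots,s_N$ be an $L^2$ orthonormal basis of the harmonic spinors of one chirality. Given $x\in M$, a unitary change of basis makes all but $2^{2k-1}$ of them vanish at $x$. Hence $\sum_a|s_a(x)|^2\le 2^{2k-1}B_i/\mathrm{vol}(g_i)$. Integrating gives $N\le2^{2k-1}$ for large $i$.
\end{proof}

\begin{thm}[\cite{H,W}]\label{scal}
If $M^{4k}$ is a closed connected spin manifold of nonnegative scalar curvature, then $|\A(M)|\le2^k$.
\end{thm}

\begin{proof}
Suppose $\A(M)\ne0$. Then $M$ has a nonzero parallel spinor and is Ricci flat. By the splitting theorem \cite{CG}, a finite cover is the product of a torus and a simply connected manifold. The torus is a point, because $\A\ne0$. Each de Rham factor of this cover has a parallel spinor and nonzero $\A$-genus. By \cite{W}, its holonomy is $SU(2m)$, $Sp(m)$ or $Spin(7)$. Its dimension is then $4m$, $4m$ or $8$, and $|\A|$ is $2$, $m+1$ or $1$ respectively. The result follows since $\A$ is multiplicative under products and finite covers.
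\end{proof}

For a closed oriented orbifold $N$, we write $\int_N\A$ for the integral of the $\A$-form of a metric. It does not depend on the metric. The element $-1\in SO(8)$ has the two lifts $\pm e_1\cdots e_8$ in $Spin(8)$, both of order two. The next statement is a special case of Kawasaki's index theorem.

\begin{thm}[\cite{Ka}]\label{kaw}
Let $N^8$ be a closed spin orbifold whose singular points are all modelled on $\R^8/\pm1$. At a singular point $p$, let $\epsilon_p\,e_1\cdots e_8$ be the lift of $-1$ given by the spin structure, where $\epsilon_p=\pm1$. Then the index of the Dirac operator is
$$\int_N\A+\frac1{32}\sum_p\epsilon_p .$$
In particular, this number is an integer.
\end{thm}

\section{Local Ricci flat models}

We need two explicit families of metrics. Write the round metric of $S^{2d-1}\subset\C^d$ as $\eta^2+g_{FS}$, where $\eta$ is dual to the unit Hopf field and $g_{FS}$ is pulled back from $\C P^{d-1}$. Let $\Z_d$ act on $\C^d$ by scalars. On $\{r>\delta\}\subset\C^d/\Z_d$ put
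\begin{equation}\label{calabi}
e_\delta=\Big(1-\frac{\delta^{2d}}{r^{2d}}\Big)^{-1}dr^2+r^2\Big(1-\frac{\delta^{2d}}{r^{2d}}\Big)\eta^2+r^2g_{FS}.
\end{equation}
For $\delta>0$, the completion adds a copy of $\C P^{d-1}$ at $r=\delta$ and is diffeomorphic to the blow up of $\C^d/\Z_d$ at the origin. The resulting metric is smooth, $U(d)$ invariant, Ricci flat and K\"ahler, with K\"ahler form $\frac12d(r^2\eta)$ \cite{Ca,EH}. It is isometric to $\delta^2e_1$. As $\delta\to0$, it converges smoothly to the flat metric $e_0$ on compact subsets of $\{r>0\}$. For $d=2$ this is the Eguchi--Hanson space, which we denote by $E_\delta$. We set $E_0=\C^2/\pm1$.

\begin{lem}\label{corr}
Let $\psi=r^2$ on $E_\delta$, where $\delta\ge0$. Then $\Delta\psi=8$, and there is a smooth $U(2)$ invariant symmetric tensor $k_\delta$ such that
$$\frac{d}{dt}\Big|_{t=0}\Ric(e_\delta+tk_\delta)=\Hess\psi .$$
Moreover, $|\nabla^a\psi|+|\nabla^ak_\delta|\le C_ar^{2-a}$ with $C_a$ independent of $\delta$, and $k_\delta\to k_0$ smoothly on compact subsets of $\{r>0\}$.
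\end{lem}

\begin{proof}
Let $J$ be the complex structure of $E_\delta$. The function $\psi/2$ is a moment map for the Hopf action. So $\psi$ is smooth and $\Hess\psi$ is $J$ invariant. For a radial function $u$ we have
$$\Delta u=r^{-3}\Big(\frac{r^4-\delta^4}{r}\,u'\Big)'.$$
This gives $\Delta\psi=8$. It also gives $\Delta\varphi=-\psi$ for the smooth function $\varphi=\varphi(\psi)$ defined by
$$\frac{d\varphi}{d\psi}=-\frac{\psi^3-\delta^6}{12(\psi^2-\delta^4)}=-\frac1{12}\Big(\psi+\frac{\delta^4}{\psi+\delta^2}\Big).$$
Put $k_\delta=\Hess\varphi+J^*\Hess\varphi$. This is a variation through K\"ahler metrics, and it changes the logarithm of the volume form at the rate $\Delta\varphi$. Hence the variation of the Ricci tensor is
$$-\frac12\big(\Hess\Delta\varphi+J^*\Hess\Delta\varphi\big)=\Hess\psi .$$
The estimates for $\delta=0$ and $\delta=1$, as well as the convergence, follow from the explicit formulas. The estimates for other $\delta$ follow by scaling.
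\end{proof}

For the second family, identify $\R^3$ with the imaginary quaternions. Let $m\in\{1,2\}$, with $\Z_2=\{\pm1\}$. The map $y\mapsto x=yi\bar y$ defines a principal circle bundle
\begin{equation}\label{hopf}
(\HH\setminus0)/\Z_m\longrightarrow\R^3\setminus0,
\end{equation}
whose orbits are those of right multiplication by $e^{it}$. Let $\theta$ be its standard connection form, with integral $2\pi$ over each fiber. For $\ell>0$, the metric
\begin{equation}\label{tn}
V|dx|^2+\ell^2V^{-1}\theta^2,\qquad V=1+\frac{m\ell}{2|x|},
\end{equation}
is Ricci flat and extends to a smooth orbifold metric on $\HH/\Z_m$. It is the Taub--NUT metric, or its quotient by $\pm1$ \cite{Ha}.

Take $m=2$. Right multiplication by $j$ induces an isometric involution of $\HH/\pm1$. It covers $x\mapsto-x$ and sends $\theta$ to $-\theta$. From now on, $I$ denotes left multiplication by $i$. This complex structure commutes with the involution and with the circle action.

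\begin{lem}\label{frame}
Frame $(\HH\setminus0)/\pm1$ by the vertical field and the horizontal lifts of the coordinate fields of $\R^3$. The spin structure defined by this frame extends over the blow up of $\HH/\pm1$ with respect to $I$.
\end{lem}

\begin{proof}
The vertical direction at $y$ is $u=yi/|y|$. For an imaginary quaternion $e$, the vector $eu$ is horizontal and $dx(eu)=-2|y|e$. Up to lengths and fixed signs, the frame is therefore $(u,iu,ju,ku)$. In this frame, $I$ and its standard holomorphic $2$-form have constant coefficients. So the spin structure is the one determined by this trivialization of the canonical bundle. The form extends without zeros over the blow up of $\C^2/\pm1$, and the spin structure extends with it.
\end{proof}

\section{Resolution of singular sets of codimension four}

We now prove Theorem \ref{res}. The first lemma is the logarithmic cut off used by Gao and Yau \cite{GY}.

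\begin{lem}\label{jet}
Let $S$ be a compact submanifold or singular stratum of a Riemannian orbifold $(X,g)$, and let $r$ be the distance to $S$. Let $\bar g$ be a smooth metric near $S$ with $\bar g-g=O(r^2)$. For small $\rho>0$ there is a function $\chi(r)\in[0,1]$, equal to $1$ for $r\le\rho^2$ and to $0$ for $r\ge\rho$, such that
$$\Ric\big((1-\chi)g+\chi\bar g\big)=(1-\chi)\Ric(g)+\chi\Ric(\bar g)+o(1)$$
uniformly as $\rho\to0$.
\end{lem}

\begin{proof}
Take $\chi$ to be a fixed smooth function of $\log r/\log\rho$. Then
$$r|\nabla\chi|+r^2|\nabla^2\chi|\le \frac{C}{|\log\rho|}.$$
Since $\bar g-g=O(r^2)$ and $\nabla(\bar g-g)=O(r)$, the $1$-jets of the three metrics differ by $O(\rho)$ on $\{r\le\rho\}$. In local charts, the second derivatives of the interpolated metric are $(1-\chi)\partial^2g+\chi\partial^2\bar g+O(|\log\rho|^{-1})$. The Ricci tensor is affine in the second derivatives, with coefficients depending smoothly on the $1$-jet. The lemma follows.
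\end{proof}

Let $X$, $S$ and $I$ be as in Theorem \ref{res}, and let $g_S$ be the induced metric on $S$. The unitary normal frames modulo $\pm1$ form a principal $U(2)/\pm1$ bundle over $S$. Since $I$ is parallel, the normal connection is a connection on this bundle. Let $Z_\delta\to S$ be the associated bundle with fiber $E_\delta$, and let $\gamma_\delta=g_S\oplus e_\delta$ be its connection metric. Using the same horizontal and vertical spaces, define
$$g_\delta=\gamma_\delta+q,\qquad q=\psi h\oplus\sigma k_\delta,\qquad h=\frac14\Ric(g_S),\qquad\sigma=\frac12\,\mathrm{tr}\,h .$$

\begin{lem}\label{model}
There are constants $r_0,C>0$, independent of $\delta\ge0$, such that $g_\delta$ is a metric on $\{r\le r_0\}\subset Z_\delta$ and satisfies $|\Ric(g_\delta)|\le Cr$ there.
\end{lem}

\begin{proof}
By Lemma \ref{corr}, $|q|\le Cr^2$, so $g_\delta$ is a metric for small $r$.

The projection $(Z_\delta,\gamma_\delta)\to S$ is a Riemannian submersion with totally geodesic Ricci flat fibers. Its O'Neill tensor is given by the Killing fields generated by the curvature of the connection. The horizontal divergence of this tensor is given in the same way by the codifferential of the curvature. By \eqref{calabi}, these Killing fields have length $O(r)$. O'Neill's formulas \cite[9.36]{Be} then give
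\begin{equation}\label{on}
\Ric(\gamma_\delta)=\Ric(g_S)\oplus0+O(r).
\end{equation}

Fix a point with $r=s$ lying over $x\in S$. Use normal coordinates at $x$ and trivialize the bundle by radial parallel transport. On the set $B(x,s)\times\{s/2\le r\le2s\}$, multiply all metrics by $s^{-2}$. The rescaled product metrics of $T_xS\times E_\delta$ have uniformly bounded geometry there, since they depend only on $\delta/s\in[0,1]$. Let $q^x=\psi h(x)\oplus\sigma(x)k_\delta$ with respect to the product splitting. In the rescaled $C^2$ norm, $\gamma_\delta$ differs from the product metric by $O(s^2)$, while $q=O(s^2)$ and $q-q^x=O(s^3)$. Scaling back, we get
\begin{equation}\label{lin}
\Ric(g_\delta)=\Ric(\gamma_\delta)+\Ric'(q^x)+O(s)
\end{equation}
at the given point, where $\Ric'$ is the linearization of the Ricci tensor at the product metric.

As $h(x)$ is a constant tensor on the flat factor,
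$$\Ric'(\psi h(x)\oplus0)=\Big(-\frac12\Delta\psi\;h(x)\Big)\oplus\Big(-\frac12\,\mathrm{tr}\,h(x)\,\Hess\psi\Big).$$
By Lemma \ref{corr}, the first summand is $-\Ric(g_S)(x)$, and the second is cancelled by $\Ric'(0\oplus\sigma(x)k_\delta)$. Together with \eqref{on} and \eqref{lin}, this proves the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
Identify a neighborhood of $S$ in $X$ with a neighborhood of $S$ in $Z_0$ by the normal exponential map. Locally $S$ is the fixed set of an isometry, so it is totally geodesic. Hence $g-\gamma_0=O(r^2)$, and therefore $g-g_0=O(r^2)$.

Apply Lemma \ref{jet} with $\bar g=g_0$. By Lemma \ref{model}, for small $\rho$ we obtain a metric which equals $g_0$ on $\{r\le\rho^2\}$ and has $|\Ric|\le\max|\Ric(g)|+\varepsilon/2$. Fix such a $\rho$ with $C\rho^2<\varepsilon/2$. Replace $\{r\le\rho^2/2\}$ by the corresponding part of $(Z_\delta,g_\delta)$. On $\{\rho^2/2\le r\le\rho^2\}$, interpolate between $g_\delta$ and $g_0$ with a fixed cut off function. On this annulus $g_\delta\to g_0$ smoothly as $\delta\to0$. So for small $\delta$ we get a metric on $M$ with the required Ricci bound.

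The metric is unchanged on $\{r\ge\rho\}$, and every point of $M$ lies within $O(\rho)$ of this set. Since $S$ has codimension four, the intrinsic diameter of this set tends to $D(g)$ as $\rho\to0$. Hence the diameter bound also holds if $\rho$ was chosen small enough.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $T$ be a flat $3$-torus, and let $P$ be the set of eight fixed points of $x\mapsto-x$. Choose a set $Q=-Q$ of sixteen further points, and put $T^\circ=T\setminus(P\cup Q)$.

\begin{lem}\label{bundle}
There is a principal circle bundle $Y^\circ\to T^\circ$ with a connection $\theta$ and an involution $\iota$ such that:

(1) $\iota$ covers $x\mapsto-x$, inverts the circle action, and satisfies $\iota^*\theta=-\theta$;

(2) near each point of $P$, after a translation of the base, $(Y^\circ,\theta)$ is the model \eqref{hopf} with $m=2$, and $\iota$ is right multiplication by $j$;

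(3) near each point of $Q$, $(Y^\circ,\theta)$ is the model with $m=1$ and with the circle action reversed.
\end{lem}

\begin{proof}
Remove small balls around $P\cup Q$ from $T$ and divide by $\pm1$. We obtain a compact $3$-manifold $B$ bounded by eight projective planes and eight spheres. Since $-1$ reverses the orientation of $T$, the given double cover of $B$ is its orientation cover.

Circle bundles with an involution as in (1) correspond to $O(2)$ bundles over $B$ whose associated double cover is identified with this one. They are classified by their Euler classes in
$$H^2(B;\Z^w)\simeq H_1(B,\partial B;\Z),$$
where $\Z^w$ is the orientation system. Take the class of eight arcs, running from the eight projective planes to the eight spheres. In $T$, two lifted arcs leave each point of $P$ and one arrives at each point of $Q$. Up to a common sign, the circle bundle therefore has degree $2$ around each point of $P$ and degree $-1$ around each point of $Q$.

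On each boundary component of $B$, the group $H^2(\,\cdot\,;\Z^w)$ is infinite cyclic and is detected by this degree. After reversing all the arcs if necessary, the bundle and the involution are thus isomorphic to the required models near the punctures. The model connections extend over $B$ by a partition of unity.
\end{proof}

Add one point to $Y^\circ$ over each point of $P\cup Q$. This gives a closed $4$-orbifold $Y$ which is smooth over $Q$ and has eight singular points of type $\HH/\pm1$ over $P$. These eight points are the only fixed points of $\iota$.

\begin{lem}\label{Y}
There is a constant $D_0$ such that, for every $\varepsilon>0$, the orbifold $Y$ has an $\iota$ invariant metric with $|\Ric|\le\varepsilon$ and diameter at most $D_0$. Near each singular point, it is a constant multiple of the Euclidean metric of $\HH/\pm1$.
\end{lem}

\begin{proof}
Fix a smooth even function $v\ge0$ on $T^\circ$ which equals $1/|x-p|$ near $p\in P$ and $1/(2|x-p|)$ near $p\in Q$. For $0<\ell\le1$, consider the $\iota$ invariant metric
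$$(1+\ell v)|dx|^2+\frac{\ell^2}{1+\ell v}\,\theta^2 .$$
Over a fixed neighborhood of $P\cup Q$ it is \eqref{tn}, so it is Ricci flat there and extends to $Y$. Over the rest of $T$, write locally $\theta=dt+\alpha$ and use $\ell t$ as the fiber coordinate. The metric then differs from a flat one by $O(\ell)$ in $C^2$. Thus $|\Ric|=O(\ell)$ on $Y$. The diameter is bounded independently of $\ell$, because $\sqrt v$ is integrable along radial segments.

Fix $\ell$ small. In the chart $\HH$ at a singular point, the metric is invariant under $-1$ and is a multiple of the Euclidean metric at the origin. So it agrees with that multiple to first order, and Lemma \ref{jet} makes it flat near the origin. This change preserves the $\iota$ invariance.
\end{proof}

We now construct $M^8$. Let $\iota$ act diagonally on $Y\times Y$, and put
$$X=(Y\times Y)/\iota .$$
By Lemma \ref{Y}, $X$ has metrics of bounded diameter with arbitrarily small Ricci curvature. Its singular set is the image of $(P\times Y)\cup(Y\times P)$. Near each of the $64$ points of $P\times P$, it is the flat orbifold $\HH^2/G$, where $G$ is generated by
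$$J(y_1,y_2)=(y_1j,y_2j),\qquad\tau(y_1,y_2)=(y_1,-y_2).$$
Use $J$ as a complex structure to identify $\HH^2$ with $\C^4$. Then $J$ generates the scalar group $\Z_4$, and $\tau=\mathrm{diag}(1,1,-1,-1)$.

At each of these points, replace $\C^4/\Z_4$ by its blow up, with the metric \eqref{calabi} for $d=4$. Interpolate radially between $e_\delta$ and $e_0$ on a fixed small annulus. This metric is $U(4)$ invariant, so it descends to the quotient by $\tau$. Its Ricci curvature tends uniformly to zero as $\delta\to0$. We obtain an orbifold $X_1$, again with metrics of bounded diameter and arbitrarily small Ricci curvature.

The blow up is the total space of $\mathcal O(-4)\to\C P^3$. The fixed set of $\tau$ is the part lying over the two disjoint lines $P(\C^2\oplus0)$ and $P(0\oplus\C^2)$. Hence the singular set $S$ of $X_1$ is a disjoint union of sixteen closed connected $4$-manifolds, with normal cones $\R^4/\pm1$.

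Consider the component of $S$ coming from $\{p\}\times Y$. Left multiplication by $i$ on the first factor $\HH$ commutes with $G$ and belongs to $U(4)$. It is also an isometry of $Y$ near $p$ which commutes with $\iota$. So it defines an isometry of a neighborhood of the whole component, fixing the component pointwise. Its differential is a parallel orthogonal complex structure $I$ on the normal spaces. The components coming from $Y\times\{p\}$ are treated in the same way.

Let $M^8$ be the resolution of $X_1$ with respect to $I$. By Theorem \ref{res}, $M^8$ has metrics of bounded diameter with arbitrarily small Ricci curvature. After rescaling, this shows that $M^8$ is almost Ricci flat.

\begin{lem}\label{spin}
$M^8$ is spin.
\end{lem}

\begin{proof}
Frame $Y^\circ$ by the vertical field and the horizontal lifts of the coordinate fields of $T$. In the product frame of $Y^\circ\times Y^\circ$, the differential of the free involution $\iota$ is $-1\in SO(8)$. The two lifts $\pm e_1\cdots e_8$ therefore define two spin structures $\mathfrak s_\pm$ on
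$$X^\circ=(Y^\circ\times Y^\circ)/\iota .$$
They differ by the class of the double cover.

The complement of $X^\circ$ in $M^8$ consists of a set of codimension four and two kinds of connected submanifolds of codimension two. Sixteen of these lie over the components of $S$, and $64$ come from the copies of $\C P^3$. A spin structure on $X^\circ$ extends to $M^8$ provided it extends over one generic normal disc of each of these submanifolds.

For the first kind, choose the disc in the region where $X_1$ is locally the product $Y\times Y$. By Lemma \ref{frame}, both $\mathfrak s_+$ and $\mathfrak s_-$ extend over it.

For the second kind, the boundary of the disc corresponds to $J^{\pm1}\in G$. It does not lift to a closed loop in $Y^\circ\times Y^\circ$. So $\mathfrak s_+$ and $\mathfrak s_-$ differ on this loop, and exactly one of them extends over the disc. By Lemma \ref{bundle}(2), the neighborhoods of the $64$ points are identified by maps which preserve the frame and commute with $\iota$. The sign that works is therefore the same at all $64$ points.
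\end{proof}

\begin{lem}\label{genus}
$\A(M^8)\equiv\pm8\pmod{64}$.
\end{lem}

\begin{proof}
Let $\widehat Y$ be the blow up of $Y$ at its eight singular points with respect to $I$. It is a closed connected manifold, and it is spin by Lemma \ref{frame}. The circle action and $\iota$ commute with $I$, so both extend to $\widehat Y$. A closed connected spin manifold with a nontrivial circle action has vanishing $\A$-genus \cite{AH}. Hence the orbifold $\widehat X=(\widehat Y\times\widehat Y)/\iota$ satisfies
\begin{equation}\label{zero}
\int_{\widehat X}\A=\frac12\A(\widehat Y)^2=0 .
\end{equation}

Away from neighborhoods of the $64$ points, $M^8$ and $\widehat X$ are the same blow up of $X$. Thus $M^8$ is obtained from $\widehat X$ by replacing $64$ copies of
$$U=(E\times E)/\iota$$
with $64$ copies of a manifold $W$ having the same boundary. Here $E$ is the blow up of a ball in $\HH/\pm1$, and corners are rounded. All $64$ replacements are isomorphic, including orientations. Put $N=W\cup(-U)$. Additivity of characteristic integrals and \eqref{zero} give
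\begin{equation}\label{sum}
\A(M^8)=64\int_N\A .
\end{equation}

Right multiplication by $j$ is an element of $SU(2)$ with respect to $I$, with eigenvalues $\pm\sqrt{-1}$. So $\iota$ preserves the holomorphic $2$-form of $E$. It has exactly two fixed points, both on the exceptional sphere, and its differential there is $-1$. Hence $N$ has four singular points, each of type $\R^8/\pm1$.

By Lemma \ref{frame}, the spin structure chosen in Lemma \ref{spin} also extends from $X^\circ$ over the regular part of $U$. This makes $N$ a spin orbifold. On $U$, the spin structure is given by a lift of $\iota$ to the unique spin structure of the simply connected manifold $E\times E$. There are two such lifts, and they differ by a global sign. One of them comes from an $\iota$ invariant $SU(4)$ structure. It acts at every fixed point by the same element $-Id\in SU(4)\subset Spin(8)$. For either lift, the four signs $\epsilon_p$ are therefore equal. Theorem \ref{kaw} gives
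$$\int_N\A\in\pm\frac18+\Z,$$
and the lemma follows from \eqref{sum}.
\end{proof}

By Theorem \ref{GG}, $|\A(M^8)|\le8$. With Lemma \ref{genus}, this gives $\A(M^8)=8$ for a suitable orientation.

It remains to show that $M^8$ is simply connected. Let $Y'$ be the regular part of $Y$. The circle fiber is contractible near a point of $Q$, so $\pi_1(Y')\simeq\Z^3$. The manifold $(Y'\times Y')/\iota$ is the complement of a set of codimension two in $M^8$. Hence $\pi_1(M^8)$ is finitely generated and virtually abelian, and in particular residually finite. A connected cover of finite degree $d$ is again spin and almost Ricci flat, and it has $\A=8d$. Theorem \ref{GG} forces $d=1$. Therefore $\pi_1(M^8)$ is trivial, and Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Write $k=2a+b$ with $b\in\{0,1\}$. The product of $a$ copies of $M^8$ and $b$ copies of a K3 surface is simply connected, spin and almost Ricci flat. Its $\A$-genus is $8^a2^b=2^{\lfloor3k/2\rfloor}$, which exceeds $2^k$ for $k\ge2$. The last assertion follows from Theorem \ref{scal}, because $\A$ is an oriented bordism invariant.
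\end{proof}

\begin{thebibliography}{99}

\bibitem{An} M. T. Anderson, Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem, Duke Math. J. 68 (1992).

\bibitem{AH} M. Atiyah and F. Hirzebruch, Spin-manifolds and group actions, in: Essays on Topology and Related Topics, Springer, 1970.

\bibitem{B} P. B\'erard, From vanishing theorems to estimating theorems: the Bochner technique revisited, Bull. Amer. Math. Soc. 19 (1988).

\bibitem{Be} A. L. Besse, Einstein Manifolds, Springer, 1987.

\bibitem{BK} S. Brendle and N. Kapouleas, Gluing Eguchi--Hanson metrics and a question of Page, Comm. Pure Appl. Math. 70 (2017).

\bibitem{Ca} E. Calabi, M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem{CG} J. Cheeger and D. Gromoll, The splitting theorem for manifolds of nonnegative Ricci curvature, J. Differential Geom. 6 (1971).

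\bibitem{CGH} X. Chen, J. Ge and F. Han, Almost nonnegative Ricci curvature and new vanishing theorems for genera, arXiv preprint.

\bibitem{EH} T. Eguchi and A. J. Hanson, Asymptotically flat self-dual solutions to Euclidean gravity, Phys. Lett. B 74 (1978).

\bibitem{F} L. Foscolo, ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface, J. Differential Geom. 112 (2019).

\bibitem{Ga} S. Gallot, In\'egalit\'es isop\'erim\'etriques, courbure de Ricci et invariants g\'eom\'etriques I, II, C. R. Acad. Sci. Paris 296 (1983).

\bibitem{GY} L. Z. Gao and S.-T. Yau, The existence of negatively Ricci curved metrics on three manifolds, Invent. Math. 85 (1986).

\bibitem{Gr} M. Gromov, Volume and bounded cohomology, Publ. Math. IH\'ES 56 (1982).

\bibitem{Ha} S. W. Hawking, Gravitational instantons, Phys. Lett. A 60 (1977).

\bibitem{H} N. Hitchin, Harmonic spinors, Adv. Math. 14 (1974).

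\bibitem{J} D. Joyce, A new construction of compact $8$-manifolds with holonomy $Spin(7)$, J. Differential Geom. 53 (1999).

\bibitem{JK} D. Joyce and S. Karigiannis, A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces, J. Differential Geom. 117 (2021).

\bibitem{KL} V. Kapovitch and J. Lott, On noncollapsed almost Ricci-flat $4$-manifolds, Amer. J. Math. 141 (2019).

\bibitem{Ka} T. Kawasaki, The index of elliptic operators over $V$-manifolds, Nagoya Math. J. 84 (1981).

\bibitem{L} J. Lott, $\widehat A$-genus and collapsing, J. Geom. Anal. 10 (2000).

\bibitem{W} M. Y. Wang, Parallel spinors and parallel forms, Ann. Global Anal. Geom. 7 (1989).

\end{thebibliography}

\end{document}
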